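\documentclass{amsart}
\usepackage{amsmath, amssymb}
\title{A Universality Theorem for Clique Numbers of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\begin{abstract}
The densities of any finite list of subgraphs are shown to be encoded by the densities of finitely many cliques. It follows that for large fixed $d$, it is undecidable whether a polynomial inequality among the densities of $K_2,\dots,K_d$ holds for all graphs. It also follows, with no hypothesis from complexity theory, that the first $d$ clique numbers of graphs cannot be recognized in polynomial time. For graphs of bounded clique size, by contrast, the limiting clique densities are given a finite description.
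\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether the numbers of cliques of different sizes in a graph can be characterized, either exactly or asymptotically. We show that in two precise senses they cannot.

The cliques of a graph are the faces of a simplicial complex, called a flag complex, so their numbers obey the inequalities of Kruskal \cite{kruskal} and Katona \cite{katona}. For general complexes these inequalities are a complete answer. They decide whether $c_1,\dots,c_d$ are the first $d$ face numbers of a complex, in time polynomial in the number of digits of the input.

For graphs, further restrictions are known. Tur\'an \cite{turan} and Zykov \cite{zykov} bounded the clique numbers of a graph with no large clique. Frohmader proved that every flag complex has the face vector of a balanced complex \cite{balanced}, and then improved the Kruskal-Katona bound for arbitrary graphs \cite{source}. The latter paper also shows that bounds on consecutive clique numbers cannot give a characterization. Clique vectors of chordal graphs were characterized in \cite{chordal}. For general graphs, Zheng's survey \cite{zheng} reports that there is not even a plausible conjecture.

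The asymptotic problem has seen more progress. Bollob\'as \cite{bollobas} showed that a linear inequality among clique densities need only be checked on Tur\'an graphs, so the validity of such an inequality is decidable. Razborov \cite{razborov}, Nikiforov \cite{nikiforov}, and Reiher \cite{reiher} found the least density of $K_r$ for a given edge density. Ma, Wang, and Zhu \cite{mwz} and Li, Liu, and Zhang \cite{llz} recently replaced the edge by an arbitrary smaller clique, and Blekherman and Raymond \cite{br} have studied three cliques at once. The two-clique bounds are all attained by complete multipartite graphs. Shapira and Tyomkyn \cite{st} showed that clique densities cannot even distinguish a random graph from a suitable complete multipartite graph.

Arbitrary subgraphs behave very differently. Hatami and Norine \cite{hn} proved that inequalities among general subgraph densities are undecidable. Gervens, Grohe, H\"artel, and da Silva Fonseca \cite{gghs} proved that realizing prescribed homomorphism counts is NEXP-hard when the graphs being counted are part of the input. Both results rely on the freedom to choose which graphs to count.

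Our main result, Theorem~\ref{main}, is that cliques alone already have the complexity of the general problem. For any graphs $F_1,\dots,F_r$, the region of possible densities of $F_1,\dots,F_r$ can be recovered, by rational functions, from the region of possible densities of $K_2,\dots,K_d$ for some $d$. Every polynomial inequality among subgraph densities is therefore equivalent to one polynomial inequality among clique densities. For example, this is true of each case of Sidorenko's conjecture.

The paper is organized as follows. Section 2 gives the definitions and ends with the statement of the main theorem. Section 3 proves it. The main difficulty is that clique numbers do not record which vertices a clique uses. We attach several small cliques to one large clique by random bipartite graphs of different densities. The size of the common neighborhood of a small set of vertices then reveals how many of them lie in each small clique. Lemma~\ref{key} shows that every graph with nearly the same clique densities contains classes that behave in the same way.

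Section 4 draws two consequences for every large fixed $d$. Theorem~\ref{undecidable} states that polynomial inequalities among the densities of $K_2,\dots,K_d$ are undecidable. Theorem~\ref{lower} states that recognizing the first $d$ clique numbers of graphs on $N$ vertices takes time $N^{\Omega(1)}$, even nondeterministically, whereas the Kruskal-Katona criterion takes time polynomial in $\log N$. Nevo \cite{nevo} proposed computational complexity as a measure of whether a set of face vectors can be characterized. By that measure, there is no Kruskal-Katona theorem for graphs. Our values of $d$ are very large, and we do not estimate them.

These results put no bound on the size of the largest clique. Section 5 shows that this is essential. For flag complexes of a fixed dimension, we describe the limiting face densities by finitely many polynomial maps, and inequalities among them are decidable.

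\section{Background and definitions}

We first fix the language in which the main theorem is stated.

\subsection{Graphs and densities}

Graphs are finite and simple. The \emph{$j$-th clique number} $\cl_j(G)$ is the number of cliques of $G$ with $j$ vertices. If $G$ has $N\geq1$ vertices, its \emph{$j$-th clique density} is
$$t_j(G)=j!\,\cl_j(G)/N^j.$$
Thus $t_0=t_1=1$. For a rational function $f$ of $t_2,\dots,t_d$, we write $f(G)$ for its value at the clique densities of $G$.

\begin{definition}
A \emph{graphon} is a symmetric measurable function $W:\Omega^2\to[0,1]$, where $\Omega$ is a probability space. The \emph{density} of a graph $F$ in $W$ is
$$t(F,W)=\E\prod_{vw\in E(F)}W(x_v,x_w),$$
where the $x_v$ are independent points of $\Omega$. We put $t_j(W)=t(K_j,W)$.
\end{definition}

A graph is a graphon on its vertex set with the uniform measure, and then the two definitions of $t_j$ agree. In the other direction, we have the following standard fact \cite{ls}.

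\begin{lemma}\label{sample}
For every finite list of graphs there is a constant $C$ with this property. For every graphon $W$ and every $N\geq1$, some graph $G$ on $N$ vertices has $|t(F,G)-t(F,W)|\leq CN^{-1/2}$ for all $F$ in the list.
\end{lemma}

Indeed, choose $N$ independent points and join $x$ to $y$ with probability $W(x,y)$. Each $t(F,G)$ has mean $t(F,W)+O(1/N)$ and variance $O(1/N)$, so Chebyshev's inequality applies.

\subsection{Patterns and structures}

It costs nothing to allow several relations at once, and we will need them in Section 4. Fix a finite nonempty set of \emph{labels}.

\begin{definition}
A \emph{pattern} is a finite directed multigraph without loops in which each arc has a label. A \emph{structure} $\bW$ is a probability space $\Omega$ together with a measurable function $W_\sigma:\Omega^2\to[0,1]$ for each label $\sigma$. The density $t(F,\bW)$ of a pattern $F$ is the expected value of $\prod W_\sigma(x_v,x_w)$. The product is over the arcs of $F$, with $v$ the tail, $w$ the head, and $\sigma$ the label. A structure is \emph{finite} if $\Omega$ is a finite set with the uniform measure and each $W_\sigma$ takes values in $\{0,1\}$.
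\end{definition}

To \emph{blow up} a finite structure is to replace every point by the same number of copies. This changes no density.

To treat a graph $F$ as a pattern, use one label and replace each edge by two opposite arcs. The density of this pattern in a structure with function $W$ is the density of $F$ in the graphon $W(x,y)W(y,x)$. Every graph is also a finite structure, and for graphs the two notions of density agree.

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $F_1,\dots,F_r$ be patterns. There are positive integers $d$, $K$, and $C$, a polynomial $Q\in\mathbb{Q}[t_2,\dots,t_d]$, and rational functions $y_1,\dots,y_r,\rho$ in $Q^{-1}\mathbb{Q}[t_2,\dots,t_d]$ with the following properties.
\begin{enumerate}
\item[(a)] For every graph $G$ with $Q(G)\neq0$, there is a structure $\bW$ such that
$$|y_i(G)-t(F_i,\bW)|\leq\rho(G)\quad\text{for all }i.$$
\item[(b)] For every finite structure $H$ on $n\geq C$ points, there is a graph $G$ on $n^K$ vertices such that $Q(G)\neq0$, $\rho(G)\leq C/n$, and
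$$|y_i(G)-t(F_i,H)|\leq C/n\quad\text{for all }i.$$
\end{enumerate}
\end{theorem}

The functions $y_i$ decode the densities of the $F_i$ from clique densities, and $\rho$ bounds the error. Part (a) says that the decoding is sound for every graph. Part (b) says that every finite structure is encoded in a graph of polynomial size.

\section{Proof of the main theorem}

The proof has two stages. Lemmas~\ref{read} through~\ref{model} recover the densities of colored cliques from the densities of uncolored ones. Lemma~\ref{copy} recovers the densities of arbitrary patterns from those of colored cliques.

Some of the ideas are familiar from the theory of quasirandomness. We recognize the parts of a graph by their degrees, as Lov\'asz and S\'os \cite{sos} do, and we detect quasirandomness by codegrees, as Chung, Graham, and Wilson \cite{cgw} do. Auxiliary bipartite graphs that align different parts are used by Cooper, Kr\'al', and Martins \cite{ckm}. Those arguments may count any subgraph, while we may count only cliques.

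\begin{definition}
A \emph{$c$-partite system} consists of probability spaces $\Omega_1,\dots,\Omega_c$, called \emph{classes}, and measurable \emph{kernels} $W_{ij}:\Omega_i\times\Omega_j\to[0,1]$ for $i<j$. Given $\bs\in\mathbb{Z}_{\geq0}^c$, choose $s_i$ independent points from each $\Omega_i$. The density $\gamma_\bs$ is the expected product of the kernels over all pairs of chosen points in different classes.
\end{definition}

Call $\bs$ \emph{monochromatic} if it has at most one nonzero entry. In that case $\gamma_\bs=1$. Write $|\bs|=\sum s_i$ and $\bs!=\prod s_i!$, and let $\be_i$ be the $i$-th unit vector.

Fix $c\geq1$ and $m\geq3$, and let $\cS=\{\bs:|\bs|\leq m\}$. Through Lemma~\ref{model}, all constants depend only on $c$ and $m$. Choose primes $p_1\geq5$ and $p_{i+1}\geq4p_i$, and put
$$\beta_i=1/p_i,\qquad \theta_i=1-\beta_i,\qquad \theta^\bs=\prod_i\theta_i^{s_i}.$$
We call the numbers $\theta^\bs$ with $\bs\in\cS$ the \emph{nodes}. They are distinct. Indeed, if $i$ is the last index at which $\bs$ and $\br$ differ, then $\theta^\bs/\theta^\br$ has nonzero $p_i$-adic valuation.

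\begin{construction}\label{constr}
Given a $c$-partite system and $0<\eps<1/c$, form a graphon on a space $X$ of measure $1-c\eps$ together with the classes $\Omega_i$, each scaled to have measure $\eps$. It equals $1$ on $X^2$ and on each $\Omega_i^2$. It equals $\theta_i$ between $X$ and $\Omega_i$, and $W_{ij}$ between $\Omega_i$ and $\Omega_j$.
\end{construction}

Sort the cliques of this graphon by how many points they have in each class. This shows that its $j$-th clique density is $\Phi_j(\eps,\gamma)+O_j(\eps^{m+1})$, where
$$\Phi_j(\eps,\gamma)=\sum_{\bs\in\cS,\ |\bs|\leq j}\frac{j!}{\bs!\,(j-|\bs|)!}\,\eps^{|\bs|}\gamma_\bs\,\big((1-c\eps)\theta^\bs\big)^{j-|\bs|}.$$
We use this formula for arbitrary real vectors $\gamma$ whose monochromatic entries are $1$. Then $\Phi_0=\Phi_1=1$. For every polynomial $q(x)=\sum q_jx^j$ we have
\begin{equation}\label{umbral}
\sum_jq_j\Phi_j(\eps,\gamma)=\sum_{\bs\in\cS}\frac{\eps^{|\bs|}\gamma_\bs}{\bs!}\,q^{(|\bs|)}\big((1-c\eps)\theta^\bs\big).
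\end{equation}

We need two kinds of polynomial $q$. The first kind isolates one term of (\ref{umbral}).

\begin{lemma}\label{read}
For each nonzero $\br\in\cS$, there is a polynomial $\ell_\br\in\mathbb{Q}[x]$ such that for every $\bs\in\cS$, the polynomial $\ell_\br^{(|\bs|)}(x)-\br!\,\delta_{\br\bs}$ is divisible by $(x-\theta^\bs)^{m+1}$.
\end{lemma}

\begin{proof}
This is Hermite interpolation at distinct rational points.
\end{proof}

The second kind will penalize every way in which a graph can differ from Construction~\ref{constr}. Define intervals
$$I_i=[1-2.1\beta_i,\ 1-0.9\beta_i],\qquad J_i=[1-1.3\beta_i,\ 1-0.9\beta_i].$$
The $I_i$ are pairwise disjoint, and $\theta_i^2$ is in the interior of $I_i\setminus J_i$. For $i<j$ we have $\theta_i\theta_j\in J_i$.

\begin{lemma}\label{penalty}
There are a real polynomial $u$ and constants $\alpha,\alpha'\in(0,1]$ such that
\begin{enumerate}
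\item[(i)] $u(1)=0$, $u'(1)<0$, $u(\theta_i)=0$ for all $i$, and on $[0,1]$,
$$u(x)\geq\alpha'(1-x)\min_i(x-\theta_i)^2;$$
\item[(ii)] $u'(\theta_i^2)=-1$, and $u'(x)\geq-1+\alpha(x-\theta_i^2)^2$ on $I_i$;
\item[(iii)] $|u'(x)|\leq\frac{\alpha}{16c}(x-\theta_i\theta_j)^2$ on $J_i$ whenever $i<j$;
\item[(iv)] $u^{(|\bs|-1)}(\theta^\bs)=u^{(|\bs|)}(\theta^\bs)=0$ whenever $3\leq|\bs|\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a smooth function with these properties. Let $u_0$ be a sum of $c$ nonnegative smooth bumps. The $i$-th is supported in a closed interval around $\theta_i^2$ that lies in $I_i\setminus J_i$ and contains no other node. Choose it so that its derivative has minimum $-1$, attained only at $\theta_i^2$, and $u_0'''(\theta_i^2)>0$. Then for some $\alpha\in(0,1]$ we have $u_0'(x)\geq-1+3\alpha(x-\theta_i^2)^2$ on each $I_i$.

Let $u_1$ be a smooth function on $[0,1]$ that equals $1-x$ near $1$, equals $(x-\theta_i)^2$ near each $\theta_i$, equals $1$ near every other node, and is positive elsewhere. Then $u_1'(x)=O((x-\theta^\bs)^2)$ whenever $|\bs|=2$. So for small $\lambda>0$, the function $u_0+\lambda u_1$ satisfies (i)--(iv), with $2\alpha$ in (ii) and half the stated bound in (iii).

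Let $\delta>0$. Weierstrass approximation, followed by a small Hermite correction, gives a polynomial $u$ for which $g=u-u_0-\lambda u_1$ has the following properties. Its derivatives of orders $0,\dots,m$ vanish at all nodes and are at most $\delta$ in absolute value on $[0,1]$. By Taylor's theorem, $|g(x)|$ and $|g'(x)|$ are at most $\delta(x-z)^2$ for every node $z$. Since $1$ and the $\theta_i$ are nodes, $\min_z(x-z)^2=O\big((1-x)\min_i(x-\theta_i)^2\big)$ on $[0,1]$. Hence (i)--(iv) hold for $u$ when $\delta$ is small.
\end{proof}

Let $q_*(x)=\int_1^xu$, and let $d$ be the largest of the degrees of $q_*$ and the $\ell_\br$. The next lemma is the heart of the proof.

\begin{lemma}\label{key}
There are $\eps_0>0$ and $C$ with the following property. Let $0<\eps\leq\eps_0$, and let $(\gamma_\bs)_{\bs\in\cS}$ be a real vector whose monochromatic entries are $1$. Suppose that a graphon $W$ satisfies
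$$1-t_2(W)\leq\eps\qquad\text{and}\qquad|t_j(W)-\Phi_j(\eps,\gamma)|\leq\eps^m\quad(2\leq j\leq d).$$
Then some $c$-partite system has densities $\tilde\gamma_\bs$ with $|\tilde\gamma_\bs-\gamma_\bs|\leq C\eps$ for all $|\bs|<m$.
\end{lemma}

\begin{proof}
Multiply the measure on $\Omega$ by $1/(1-c\eps)$, and from now on write $\eps$ for $\eps/(1-c\eps)$. The total measure becomes $1+c\eps$. We write $|A|$ for the measure of $A$. For a tuple $S=(v_1,\dots,v_s)$ let $W(S)=\prod_{i<j}W(v_i,v_j)$, and for a polynomial $q$ let
$$\Lambda_q=\sum_jq_j\int_{\Omega^j}W(S)\,dS.$$
We only use $q=q_*$ and $q=\ell_\br$. For these, the hypothesis and (\ref{umbral}), after rescaling, give
\begin{equation}\label{hyp}
\Lambda_q=\sum_{\bs\in\cS}\frac{\eps^{|\bs|}\gamma_\bs}{\bs!}\,q^{(|\bs|)}(\theta^\bs)+O(\eps^m).
\end{equation}

\medskip\noindent\emph{Step 1: finding the large clique.}
Let $\tau\in(0,1)$ be a constant to be chosen below. Implied constants may depend on $\tau$, and $\eps_0$ is chosen last. Let $P$ be the set of $v$ with $\int(1-W(v,w))\,dw>\tau$, and let $X=\Omega\setminus P$. Since $\int_{\Omega^2}(1-W)\leq2\eps$, we have $|P|\leq2\eps/\tau$. Put
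$$\xi=|X|-1=c\eps-|P|,\qquad \eta=\int_{X^2}(1-W),\qquad h(S)=\int_X\prod_{v\in S}W(v,x)\,dx.$$
For $v\in P$ we have $h(v)<1+c\eps-\tau\leq1-\tau/2$. In particular, $h(S)\in[0,1]$ for every nonempty tuple $S$ from $P$.

Sorting coordinates according to whether they lie in $P$ gives
$$\int_{\Omega^j}W(S)\,dS=\sum_s\binom js\int_{P^s}W(S)\int_{X^{j-s}}W(T)\prod_{v\in S,\,x\in T}W(v,x)\,dT\,dS.$$
Replacing $W(T)$ by $1$ turns the inner integral into $h(S)^{j-s}$ and changes it by $O(\eta)$. For $s\geq1$, the total error is $O(\eps\eta)$. For $s=0$ we take one more term of inclusion-exclusion:
$$0\leq\int_{X^j}W(T)\,dT-|X|^j+\binom j2\eta|X|^{j-2}\leq C_j\tau\eta.$$
Here $C_j$ does not depend on $\tau$. This is because two non-edges sharing a point have weight at most $\tau\eta$, while two disjoint ones have weight $\eta^2\leq\tau|X|\eta$. Therefore
\begin{equation}\label{expand}
\Lambda_q=q(1+\xi)-\frac\eta2q''(1+\xi)+R_q+\sum_{s\geq1}\frac1{s!}\int_{P^s}W(S)\,q^{(s)}(h(S))\,dS+O(\eps\eta),
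\end{equation}
where $|R_q|\leq C_q\tau\eta$ and $C_q$ does not depend on $\tau$. Now fix $\tau$ so that $C_{q_*}\tau\leq|u'(1)|/4$. Note that the terms of (\ref{expand}) with $s>m$ total $O(\eps^{m+1})$.

\medskip\noindent\emph{Step 2: the classes and their defects.}
For $v\in P$, let $\theta(v)$ be the $\theta_i$ nearest to $h(v)$, with ties broken by the least $i$. Let $A_i=\{v\in P:\theta(v)=\theta_i\}$, and put $\theta^S=\prod_{v\in S}\theta(v)$. Define
$$D_1=\int_P(h(v)-\theta(v))^2\,dv,\qquad D_2=\sum_i\int_{A_i^2}\Big(1-W(v,w)+(h(v,w)-\theta_i^2)^2\Big)\,dv\,dw,$$
$$D=\eta+D_1+D_2,\qquad \zeta=\sum_i\big||A_i|-\eps\big|.$$
Then $|\xi|\leq\zeta=O(\eps)$, so $\xi^2=O(\eps\zeta)$. We claim that
\begin{align}
\int_{P^2}(h(S)-\theta^S)^2\,dS&\leq4cD_2+O(\eps D+\xi^2),\label{pairs}\\
\int_{P^s}(h(S)-\theta^S)^2\,dS&=O(\eps D+\xi^2)\qquad(3\leq s\leq m).\label{tuples}
\end{align}

To see this, let $f_v(x)=W(v,x)-\theta(v)$, and for a tuple $T$ let $\langle T\rangle=\int_X\prod_{v\in T}f_v(x)\,dx$. Expanding the product that defines $h$ gives
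\begin{equation}\label{fourier}
h(S)-\theta^S=\theta^S\xi+\sum_{\emptyset\neq T\subseteq S}\theta^{S\setminus T}\langle T\rangle,
\end{equation}
where $T$ runs over subtuples. In particular, $\int_P\langle v\rangle^2\,dv=O(D_1+\xi^2)$. So the difference between $h(v,w)-\theta(v)\theta(w)$ and $\langle v,w\rangle$ has squared $L^2$ norm $O(\eps D_1+\xi^2)$ on $P^2$.

For $x,x'\in X$, let $M_i(x,x')=\int_{A_i}f_v(x)f_v(x')\,dv$, and let $M=\sum M_i$. By Fubini's theorem, $\|M_i\|_2^2=\int_{A_i^2}\langle v,w\rangle^2$. Hence
$$\|M\|_2^2\leq c\sum_i\|M_i\|_2^2\leq2cD_2+O(\eps D_1+\xi^2).$$
Again by Fubini's theorem, for $k\geq2$,
$$\int_{P^k}\langle T\rangle^2\,dT=\int_{X^2}M^k\leq|P|^{k-2}\|M\|_2^2.$$
The case $k=2$ gives (\ref{pairs}). For (\ref{tuples}), square (\ref{fourier}) and integrate. The terms with $|T|\geq2$ contribute $O(\eps^{s-2}\|M\|_2^2)$, and the others contribute $O(\eps^{s-1}D_1+\xi^2)$.

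\medskip\noindent\emph{Step 3: bounding the defects.}
We bound the terms of (\ref{expand}) from below for $q=q_*$. Since $q_*(1)=q_*'(1)=0$, and by the choice of $\tau$, the three terms before the sum total at least $|u'(1)|\eta/8-O(\xi^2)$. By Lemma~\ref{penalty}(i), the term $s=1$ is at least $\alpha'\tau D_1/2$. By Lemma~\ref{penalty}(iv) and (\ref{tuples}), the terms with $3\leq s\leq m$ are $O(\eps D+\xi^2)$.

It remains to consider $s=2$. Call $v\in P$ \emph{typical} if $|h(v)-\theta(v)|\leq\beta_c/100$. The other points have measure $O(D_1)$, so the pairs containing one have measure $O(\eps D_1)$. Let $v\in A_i$ and $w\in A_j$ be typical, with $i\leq j$. We have
$$h(v)+h(w)-|X|\leq h(v,w)\leq h(v).$$
Since $|\xi|\leq\beta_c/100$ for small $\eps$, this puts $h(v,w)$ in $I_i$ if $i=j$, and in $J_i$ if $i<j$.

Write $z=h(v,w)-\theta_i\theta_j$, so $z^2\leq1$, and abbreviate $W(v,w)$ to $W$. If $i=j$, Lemma~\ref{penalty}(ii) gives
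$$W\,u'(h(v,w))\geq-1+(1-W)+\alpha Wz^2\geq-1+\frac\alpha2(1-W+z^2).$$
If $i<j$, Lemma~\ref{penalty}(iii) gives $W\,u'(h(v,w))\geq-\frac\alpha{16c}z^2$. Integrating and using (\ref{pairs}), we obtain
$$\int_{P^2}W(S)\,u'(h(S))\,dS\geq-\sum_i|A_i|^2+\frac\alpha2D_2-\frac\alpha4D_2-O(\eps D+\xi^2).$$

Altogether, for some constant $\alpha''>0$,
$$\Lambda_{q_*}\geq-\frac12\sum_i|A_i|^2+\alpha''D-O(\eps D+\xi^2+\eps^{m+1}).$$
On the other hand, Lemma~\ref{penalty} shows that every term of the sum in (\ref{hyp}) vanishes except those with $\bs=2\be_i$. Thus $\Lambda_{q_*}=-c\eps^2/2+O(\eps^m)$. Since $\sum_i(|A_i|^2-\eps^2)=O(\eps\zeta)$, we conclude for small $\eps$ that
\begin{equation}\label{Dbound}
D=O(\eps\zeta+\eps^m).
\end{equation}

\medskip\noindent\emph{Step 4: reading the densities.}
For nonzero $\br\in\cS$, let $N_\br$ be the integral of $W(S)$ over $A_1^{r_1}\times\dots\times A_c^{r_c}$. Take $q=\ell_\br$ in (\ref{expand}). The terms before the sum are $O(\eta+\xi^2)$. For $1\leq s\leq m$, the value $\ell_\br^{(s)}(h(S))$ is within $O((h(S)-\theta^S)^2)$ of $\br!$ if $S$ has $r_i$ points in each $A_i$, and of $0$ otherwise. By the definition of $D_1$, (\ref{pairs}), and (\ref{tuples}),
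$$\Lambda_{\ell_\br}=N_\br+O(D+\xi^2+\eps^{m+1}).$$
Comparing with (\ref{hyp}) and using (\ref{Dbound}), we get
$$N_\br=\eps^{|\br|}\gamma_\br+O(\eps\zeta+\eps^m).$$
The cases $\br=\be_i$ give $\zeta=O(\eps\zeta+\eps^m)$, and hence $\zeta=O(\eps^m)$. So $D$ and all the differences $N_\br-\eps^{|\br|}\gamma_\br$ are $O(\eps^m)$.

In particular, each $A_i$ has positive measure. Normalize these measures and restrict $W$ to get a $c$-partite system with densities $\tilde\gamma$. Dropping from $N_\br$ the factors $W(v,w)$ with $v$ and $w$ in the same class changes it by $O(D_2)$, and turns it into $\tilde\gamma_\br\prod|A_i|^{r_i}$. Since $\tilde\gamma_\br\in[0,1]$ and $\zeta=O(\eps^m)$, it follows that $\eps^{|\br|}(\tilde\gamma_\br-\gamma_\br)=O(\eps^m)$.
\end{proof}

To apply Lemma~\ref{key}, we need candidates for $\eps$ and $\gamma$ that are computed from the clique densities. Let $L_\br$ be the affine function of $t_2,\dots,t_d$ obtained from $\ell_\br$ by replacing each $x^j$ by $t_j$. Define
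$$\hat\eps=L_{\be_1},\qquad\hat\gamma_\bs=L_\bs/\hat\eps^{\,|\bs|},$$
except that $\hat\gamma_\bs=1$ for monochromatic $\bs$. Also let $\beta=2\sum\beta_i$, so that $0<\beta<1$.

\begin{lemma}\label{model}
Let a $c$-partite system have densities $\gamma$. If $\eps>0$ is small enough and $N\geq\eps^{-2m-2}$, then there is a graph on $N$ vertices at which
$$\hat\eps=\eps+O(\eps^{m+1}),\qquad\hat\gamma_\bs=\gamma_\bs+O(\eps)\quad(\bs\in\cS),$$
$$1-t_2=\beta\eps+O(\eps^2),\qquad t_j=\Phi_j(\hat\eps,\hat\gamma)+O(\eps^{m+1})\quad(j\leq d).$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{sample} to Construction~\ref{constr}. The resulting graph has $t_j=\Phi_j(\eps,\gamma)+O(\eps^{m+1})$ for $j\leq d$, and the estimate for $1-t_2$ follows. By (\ref{umbral}) and Lemma~\ref{read}, $L_\br=\eps^{|\br|}\gamma_\br+O(\eps^{m+1})$. This gives the estimates for $\hat\eps$ and $\hat\gamma$. It also gives $\hat\eps^{\,|\bs|}\hat\gamma_\bs=\eps^{|\bs|}\gamma_\bs+O(\eps^{m+1})$ for all $\bs\in\cS$, which implies the last estimate.
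\end{proof}

We turn to the second stage. A pattern can be counted as a colored clique if each of its vertices and arcs has its own class. The work lies in forcing these classes to carry copies of one structure.

\begin{lemma}\label{copy}
Let $F_1,\dots,F_r$ be patterns with $e_1,\dots,e_r$ arcs. There are an integer $c$, vectors $\bk,\bff_1,\dots,\bff_r\in\mathbb{Z}_{\geq0}^c$ with $\bk$ a sum of two distinct unit vectors, and a finite set $\cZ$ of integer polynomials in the $\gamma_\bs$, such that the following hold with $\kappa=\gamma_\bk$.
\begin{enumerate}
\item[(a)] For every finite structure $H$ on $n$ points, some $c$-partite system has $\kappa=1/n$, $Z(\gamma)=0$ for all $Z\in\cZ$, and $\gamma_{\bff_i}=\kappa^{e_i}t(F_i,H)$ for all $i$.
\item[(b)] Suppose that a $c$-partite system has $\kappa>0$ and $|Z(\gamma)|\leq\eta^2$ for all $Z\in\cZ$, where $0\leq\eta\leq1$. Then some structure $\bW$ has
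$$\gamma_{\bff_i}=\kappa^{e_i}t(F_i,\bW)+O(\eta\kappa^{-3})\quad\text{for all }i,$$
with a constant that depends only on the patterns and the set of labels.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the patterns to be disjoint. We use one class $Y$, a class $V_v$ for each vertex $v$, a class $U_e$ for each arc $e$, and three classes $A_\sigma^-$, $A_\sigma^+$, $B_\sigma$ for each label $\sigma$. The pairs of classes are of three kinds.
\begin{itemize}
\item The \emph{links} are $YV_v$, $YA_\sigma^\pm$, and $B_\sigma U_e$ where $e$ has label $\sigma$.
\item The \emph{data pairs} are $A_\sigma^\pm B_\sigma$, and $V_vU_e$ where $v$ is an end of $e$.
\item All other pairs are \emph{idle}.
\end{itemize}
Write $\gamma(X_1,\dots,X_k)$ for the density that uses one point for each listed class, with repetition allowed. Let $\kappa$ be the density of one fixed link. Let $\bff_i$ use one point from each $V_v$ and each $U_e$ belonging to $F_i$. The set $\cZ$ consists of the following polynomials.
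\begin{enumerate}
\item For each idle pair $XX'$, the polynomial $\gamma(X,X')-1$.
\item For each pair $XX'$ that is a link or is of the form $A_\sigma^+B_\sigma$, the polynomials
$$\gamma(X,X')-\kappa,\qquad\gamma(X,X,X')-\kappa^2,\qquad\gamma(X,X',X')-\kappa^2.$$
\item For each end $v$ of each arc $e$, the polynomials
$$\gamma(V_v,Y,A,B_\sigma,U_e)-\kappa^3\gamma(V_v,U_e),\qquad\gamma(V_v,Y,A,B_\sigma,U_e)-\kappa^3\gamma(A,B_\sigma).$$
Here $\sigma$ is the label of $e$, and $A$ is $A_\sigma^-$ if $v$ is the tail and $A_\sigma^+$ if $v$ is the head.
\end{enumerate}
The five classes in (3) form a cycle of three links and two data pairs, and their other five pairs are idle.

For (a), let every class be a copy of the point set of $H$. Put the constant $1$ on idle pairs, and the equality relation on links. Put the relation $H_\sigma$ on $A_\sigma^-B_\sigma$, and on $V_vU_e$ whenever $v$ is the tail of an arc $e$ with label $\sigma$. Put the equality relation on the other data pairs. All polynomials in $\cZ$ vanish. In $\gamma_{\bff_i}$, the point of $U_e$ must equal the point chosen for the head of $e$, so $\gamma_{\bff_i}=n^{-e_i}t(F_i,H)$.

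For (b), first replace the kernels on idle pairs by $1$. This changes each relevant density by $O(\eta^2)$ and does not change $\kappa$. The \emph{degree functions} of a kernel are its integrals over one variable. By (2), both degree functions of each pair listed there are within $O(\eta)$ of the constant $\kappa$ in $L^2$, and hence in $L^1$.

Define a probability space $\Omega$ whose points $x$ have one coordinate $x(X)$ for each class $X$ among $Y$, the $V_v$, and the $A_\sigma^\pm$. Choose $x(Y)$ from the measure on $Y$. Given $x(Y)$, choose the other coordinates independently. The density $\pi_X(x(Y),\cdot)$ of $x(X)$ is proportional to $E_X(x(Y),\cdot)$, where $E_X$ is the kernel of the link $YX$. If that function has integral zero, use the constant density. The degree estimates give
\begin{equation}\label{markov}
\|\pi_X-E_X/\kappa\|_1=O(\eta/\kappa).
\end{equation}
They then show that the distribution of $x(X)$ is within $O(\eta/\kappa)$ of the measure on $X$ in total variation. Define $\Omega_\sigma$ in the same way from $B_\sigma$ and the classes linked to it.

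Take $v$, $e$, $\sigma$, and $A$ as in (3), and let $x\in\Omega$ and $z\in\Omega_\sigma$ be independent. Let $R$ be the kernel of $V_vU_e$ evaluated at $(x(V_v),z(U_e))$, and let $R'$ be the kernel of $AB_\sigma$ evaluated at $(x(A),z(B_\sigma))$. Then
$$\E R=\gamma(V_v,U_e)+O(\eta/\kappa),\qquad\E R'=\gamma(A,B_\sigma)+O(\eta/\kappa).$$
The integral for $\E RR'$ contains three densities $\pi_X$. Replacing them one at a time by $E_X/\kappa$, which is at most $1/\kappa$, and using (\ref{markov}), we get
$$\E RR'=\kappa^{-3}\gamma(V_v,Y,A,B_\sigma,U_e)+O(\eta\kappa^{-3}).$$
Since $R,R'\in[0,1]$, it follows from (3) that
\begin{equation}\label{agree}
\E|R-R'|\leq\E(R+R'-2RR')=O(\eta\kappa^{-3}).
\end{equation}

Let $T_\sigma^-$ be the kernel of $A_\sigma^-B_\sigma$. Let $T_\sigma^+$ be obtained from the kernel of $A_\sigma^+B_\sigma$ by scaling down, to degree $\kappa$, the row of every point of $A_\sigma^+$ whose degree exceeds $\kappa$. This changes that kernel by $O(\eta)$ in $L^1$. Define a structure on $\Omega$ by
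$$W_\sigma(x,x')=\frac1\kappa\int_{B_\sigma}T_\sigma^-\big(x(A_\sigma^-),b\big)\,T_\sigma^+\big(x'(A_\sigma^+),b\big)\,db.$$
Its values lie in $[0,1]$.

Choose independent points $x^v\in\Omega$ for the vertices of $F_i$, and $z^e\in\Omega_\sigma$ for its arcs, where $\sigma$ is the label of $e$. Up to $O(\eta/\kappa)$, the density $\gamma_{\bff_i}$ is the expected product of the kernels of the data pairs $V_vU_e$ at the points $(x^v(V_v),z^e(U_e))$. By (\ref{agree}), we may replace each factor by the corresponding $T_\sigma^\pm(x^v(A_\sigma^\pm),z^e(B_\sigma))$, at a cost of $O(\eta\kappa^{-3})$. Integrating over the $z^e$ then gives exactly $\kappa^{e_i}t(F_i,\bW)$.
\end{proof}

We can now combine the two stages.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $c$, $\bk$, the $\bff_i$, and $\cZ$ from Lemma~\ref{copy}. Choose $m\geq3$ larger than $|\bs|$ for every index $\bs$ that occurs in these data, and let $d$ be as in Lemma~\ref{key}. Put
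$$k=5+\max_ie_i,\qquad\hat\kappa=\hat\gamma_\bk,\qquad y_i=\hat\gamma_{\bff_i}/\hat\kappa^{e_i}.$$
Let $\rho_0$ be the sum of the squares of the rational functions
\begin{equation}\label{list}
\hat\kappa,\qquad\frac{\hat\eps}{\hat\kappa^{2k}},\qquad\frac{1-t_2}{\hat\eps}-\beta,\qquad\frac{t_j-\Phi_j(\hat\eps,\hat\gamma)}{\hat\eps^{\,m}},\qquad\frac{Z(\hat\gamma)}{\hat\kappa^{2k}},
\end{equation}
where $2\leq j\leq d$ and $Z\in\cZ$. Let $\rho=C_1\rho_0(1+\sum y_i^2)$ for a large integer $C_1$. These functions have a common denominator $Q$ that is a power of $L_{\be_1}L_\bk$.

For (a), let $Q(G)\neq0$, and suppose first that $\rho_0(G)\leq\delta_0$ for a small constant $\delta_0$. The third function in (\ref{list}) shows that $0<(1-t_2)/\hat\eps<1$. As $t_2\leq1$, we get $\hat\eps>0$ and $1-t_2<\hat\eps$. The first two functions show that $\hat\eps\leq\hat\kappa^{2k}\leq\eps_0$. The fourth supplies the remaining hypothesis of Lemma~\ref{key}. So there is a $c$-partite system with
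$$\gamma_\bs=\hat\gamma_\bs+O(\hat\kappa^{2k})\qquad(|\bs|<m).$$
In particular, $\kappa=\hat\kappa(1+O(|\hat\kappa|^{2k-1}))$. Since $\kappa\geq0$ and $\hat\kappa$ is small and nonzero, both are positive. The last function in (\ref{list}) now gives $Z(\gamma)=O(\kappa^{2k})$ for all $Z\in\cZ$. By Lemma~\ref{copy}(b) with $\eta=O(\kappa^k)$, there is a structure $\bW$ with
$$\hat\gamma_{\bff_i}=\hat\kappa^{e_i}t(F_i,\bW)+O(\hat\kappa^{k-3}).$$
Therefore $|y_i-t(F_i,\bW)|=O(\hat\kappa^2)=O(\rho_0)$, which is at most $\rho$ if $C_1$ is large. If instead $\rho_0(G)>\delta_0$, then any structure will do, because $\rho\geq1+|y_i|$ when $C_1\geq2/\delta_0$.

For (b), apply Lemma~\ref{model} to the system given by Lemma~\ref{copy}(a), with $\eps=n^{-2k-1}$ and $N=n^K$, where $K=(2k+1)(2m+2)$. At the resulting graph, $\hat\kappa=1/n+O(\eps)$ and $Z(\hat\gamma)=O(\eps)$. So for large $n$ we have $Q\neq0$, every function in (\ref{list}) is $O(1/n)$, and $y_i=t(F_i,H)+O(1/n)$.
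\end{proof}

\section{Consequences of the main theorem}

We first turn inequalities about patterns into inequalities about cliques. We then choose patterns that describe a computation.

\subsection{Transferring inequalities}

Fix patterns $F_1,\dots,F_r$ and the data of Theorem~\ref{main}. Let $f$ be a polynomial in $r$ variables of degree at most $k$, where $k\geq1$, and let $\|f\|$ be the sum of the absolute values of its coefficients. Write $f(\bW)$ for its value at the densities $t(F_i,\bW)$. Define
$$f^*=Q^{2k}\Big(f(y_1,\dots,y_r)+k\|f\|\,\rho(1+\rho)^{k-1}\Big).$$
This is a polynomial in $t_2,\dots,t_d$, and it is divisible by $Q$.

\begin{proposition}\label{transfer}
If $f(\bW)\geq0$ for every structure $\bW$, then $f^*(G)\geq0$ for every graph $G$. If $f(H)\leq-\delta<0$ for a finite structure $H$ on $n$ points, then $f^*(G)<0$ for a graph $G$ with at most $(n+2^{k+1}kC\|f\|/\delta)^K$ vertices.
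\end{proposition}

\begin{proof}
If each coordinate of a point of $[0,1]^r$ moves by at most $\lambda$, then $f$ changes by at most $k\|f\|\lambda(1+\lambda)^{k-1}$. With Theorem~\ref{main}(a), this proves the first claim when $Q(G)\neq0$. When $Q(G)=0$, we have $f^*(G)=0$.

For the second claim, let $n'$ be the least multiple of $n$ that is at least $2^{k+1}kC\|f\|/\delta$. Since $\delta\leq\|f\|$, we have $n'\geq C$. Blow up $H$ to $n'$ points and apply Theorem~\ref{main}(b). The second factor of $f^*(G)$ is then at most $-\delta+2^kkC\|f\|/n'<0$.
\end{proof}

\begin{corollary}
Let $F_1,\dots,F_r$ be graphs. The closure of the set of vectors $(t(F_i,H))_i$, over all graphs $H$, is the set of limits of $(y_i(G_n))_i$ along sequences of graphs with $Q(G_n)\neq0$ and $\rho(G_n)\to0$. An inequality $f(t(F_1,H),\dots,t(F_r,H))\geq0$ holds for all graphs $H$ if and only if $f^*(G)\geq0$ for all graphs $G$.
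\end{corollary}

\begin{proof}
By Section 2.2 and Lemma~\ref{sample}, the vector of densities of the $F_i$ in any structure is a limit of such vectors for graphs. Every graph is a finite structure and may be blown up. Now apply Theorem~\ref{main} and Proposition~\ref{transfer}.
\end{proof}

\subsection{Encoding a computation}

A \emph{tiling system} has a finite set of tiles, a horizontal and a vertical compatibility relation on them, and five distinguished sets of tiles, called bottom, top, left, right, and input tiles. A \emph{tiling} of size $n\geq2$ is an $n\times n$ array of tiles in which neighbors are compatible and the tiles along each side belong to the set named for that side. Its \emph{weight} is the number of cells that hold input tiles.

We use the standard simulation of machines by tilings; see \cite{boas}. For every nondeterministic one-tape Turing machine $\cM$, there is a tiling system that has a tiling of weight $a$ exactly when $\cM$ accepts the word $1^a$. If $\cM$ accepts in $b$ steps, the tiling can be taken to have size $O(a+b+1)$. The rows are successive configurations. The bottom row uses its own tiles, which must spell an initial configuration, and the input tiles are those among them that carry the input. The side conditions keep the head from entering or leaving. An accepting configuration may repeat, and the top row may show the head only in an accepting state.

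\begin{lemma}\label{machine}
For every such machine $\cM$, there are patterns $F_1,\dots,F_r$, an integer $R_0$, and polynomials $f_a$ for $a\geq0$ with the following properties. Each $f_a$ has degree at most $100$, and its coefficients are fixed rational polynomials in $a$.
\begin{enumerate}
\item[(a)] If $\cM$ does not accept $1^a$, then $f_a(\bW)\geq0$ for every structure $\bW$.
\item[(b)] If there is a tiling of size $n$ and weight $a$, then some finite structure $H$ on $n$ points has $f_a(H)=-(2R_0n)^{-100}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the labels $\prec$ and $S$, and one label for each tile. A \emph{sample} of size $\nu$ from a structure is obtained by choosing independent points $x_1,\dots,x_\nu$. For each label $\sigma$ and each ordered pair $i\neq j$, we then declare independently that $\sigma(i,j)$ holds with probability $W_\sigma(x_i,x_j)$. Write $i\sim j$ if neither $i\prec j$ nor $j\prec i$. We impose the following rules on distinct indices $i,j,l$.
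\begin{enumerate}
\item On $\{i,j,l\}$, the relation $\prec$ is asymmetric and transitive, and $\sim$ is transitive.
\item The pair $(i,j)$ carries exactly one tile $\omega(i,j)$. If $i\sim j$, then $\omega(i,l)=\omega(j,l)$ and $\omega(l,i)=\omega(l,j)$.
\item If $S(i,j)$, then one of two alternatives holds. In the first, $i\prec j$ but not $i\prec l\prec j$, the pair $(\omega(i,l),\omega(j,l))$ is vertically compatible, and $(\omega(l,i),\omega(l,j))$ is horizontally compatible. In the second, $j\prec i$, neither $i\prec l$ nor $l\prec j$, and $\omega(j,l)$, $\omega(i,l)$, $\omega(l,j)$, $\omega(l,i)$ are bottom, top, left, and right tiles respectively.
\end{enumerate}

Let $p$ be the probability that a sample of size $3$ breaks a rule. Let $d_\sim(x)$ and $d_S(x)$ be the probabilities of $1\sim2$ and of $S(1,2)$, given that $x_1=x$. Let $\kappa=\int d_\sim$, and let $\iota$ be the expected number of input tiles on the pair $(1,2)$. Put
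$$\Psi_a=p+\int(d_\sim-\kappa)^2+\int(d_S-\kappa)^2+(\iota-a\kappa^2)^2,\qquad f_a=\Psi_a-(\kappa/2R_0)^{100},$$
where $R_0$ is a large integer depending on the tiling system. Let the $F_i$ be the patterns on three vertices in which no labelled arc is repeated. By inclusion-exclusion, the probability of any event about a sample of size $3$ is an integer combination of their densities. So $f_a$ is a polynomial of the required form.

For (b), take the points $1,\dots,n$ with the usual order, the cyclic successor relation $S$, and the given tiling. Then $p=0$, $d_\sim=d_S=\kappa=1/n$, and $\iota=a/n^2$. Hence $\Psi_a=0$.

For (a), suppose that $f_a(\bW)<0$. Then $\kappa>0$. With $R=\lceil R_0/\kappa\rceil$, we have $\kappa\geq1/R$ and $\Psi_a<R^{-100}$. Take a sample of size $\nu=R^{20}$, and consider the following events.
\begin{itemize}
\item No rule is broken. This fails with probability at most $\nu^3p\leq R^{-40}$.
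\item All $d_\sim(x_i)$ and $d_S(x_i)$ are within $R^{-8}$ of $\kappa$. By Markov's inequality, this fails with probability at most $\nu R^{16}\Psi_a\leq R^{-64}$.
\item For each $i$, the proportions of $j\neq i$ with $i\sim j$ and with $S(i,j)$ are within $R^{-8}$ of $d_\sim(x_i)$ and $d_S(x_i)$. By Hoeffding's inequality, this fails with probability at most $4\nu\exp(-R^4)$.
\item The average number of input tiles on an ordered pair is within $R^{-8}$ of $\iota$. This average has variance $O(1/\nu)$, so the event fails with probability $O(R^{-4})$.
\end{itemize}
If $R_0$ is large, some sample satisfies all four.

In that sample, $\sim$ divides the indices into classes that are linearly ordered by $\prec$. Each class has $(\kappa+O(R^{-8}))\nu\geq3$ elements, so the number $n$ of classes is at most $2R$. By rule (2), $\omega(i,j)$ depends only on the classes of $i$ and $j$. For every $i$ there is a $j$ with $S(i,j)$. By rule (3), $n\geq2$, and $j$ lies in the class after that of $i$, or in the first class if $i$ is in the last. Rule (3) then shows that $\omega$ is a tiling of size $n$.

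Let $a'\leq4R^2$ be its weight. The proportion of ordered pairs that carry an input tile is $a'(\kappa^2+O(R^{-8}))=a'\kappa^2+O(R^{-6})$. By the fourth event and the bound on $\Psi_a$, it is also $a\kappa^2+O(R^{-8})$. Thus $|a-a'|=O(R^{-4})$, so $a=a'$ and $\cM$ accepts $1^a$.
\end{proof}

\subsection{Undecidability and a lower bound}

\begin{theorem}\label{undecidable}
For every sufficiently large $d$, no algorithm decides whether a given polynomial $g\in\mathbb{Q}[t_2,\dots,t_d]$ satisfies $g(G)\geq0$ for all graphs $G$. This remains true for polynomials of degree at most a certain constant.
\end{theorem}

\begin{proof}
Choose $\cM$ so that the set of $a$ for which it accepts $1^a$ is undecidable. Apply Theorem~\ref{main} to the patterns of Lemma~\ref{machine}, and form $f_a^*$ with $k=100$. The patterns do not depend on $a$. So the polynomials $f_a^*$ have bounded degree, involve a fixed set of variables, and can be computed from $a$. By Proposition~\ref{transfer} and Lemma~\ref{machine}, $f_a^*$ is nonnegative on all graphs exactly when $\cM$ does not accept $1^a$.
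\end{proof}

The exact problem is decidable, since one can try all graphs with the given number of vertices. The next theorem shows that some fixed power of that number is a lower bound on the time required. Let $\mathcal{C}_d$ be the set of vectors $(\cl_1(G),\dots,\cl_d(G))$ over all graphs $G$, written in binary.

\begin{theorem}\label{lower}
There is $\delta>0$ such that for every sufficiently large $d$, no nondeterministic Turing machine recognizes $\mathcal{C}_d$ in time $O(c_1^\delta)$ on inputs $(c_1,\dots,c_d)$ with $c_j\leq c_1^j$. In particular, $\mathcal{C}_d$ is not in NP, and so it is not in P.
\end{theorem}

\begin{proof}
By the nondeterministic time hierarchy theorem \cite{sfm}, some set $\mathcal{L}$ of binary words is recognized in nondeterministic time $O(2^\ell)$ but not in nondeterministic time $O(2^{\ell/2})$, where $\ell$ is the length of the word. To a word $w$, associate the integer $a<2^{\ell+1}$ with binary expansion $1w$. There is a nondeterministic one-tape machine $\cM$ that accepts $1^a$ exactly when $w\in\mathcal{L}$, and that does so in $2^{O(\ell+1)}$ steps. Form $f_a^*$ for this machine, and let $d$ be at least the value given by Theorem~\ref{main}.

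If $w\notin\mathcal{L}$, then $f_a^*$ is nonnegative on all graphs. If $w\in\mathcal{L}$, then there is a tiling of weight $a$ and size $2^{O(\ell+1)}$. Also $\|f_a\|=2^{O(\ell+1)}$. By Lemma~\ref{machine}(b) and Proposition~\ref{transfer}, $f_a^*(G)<0$ for a graph $G$ with at most $2^{K'(\ell+1)}$ vertices, where $K'$ is a constant.

Put $\delta=1/(3K')$, and suppose that a machine as in the statement exists. Given $w$, guess a vector with $1\leq c_1\leq2^{K'(\ell+1)}$ and $c_j\leq c_1^j$. Check, in time polynomial in $\ell$, that $f_a^*$ is negative at $t_j=j!\,c_j/c_1^j$. Then run the supposed machine on this vector. This recognizes $\mathcal{L}$ in nondeterministic time $O(2^{\ell/3})$, a contradiction.

The inputs in the statement have length $O(\log c_1)$, which gives the last assertion.
\end{proof}

\section{Graphs with no large clique}

The graphs used above contain very large cliques. We finish by showing that both theorems of Section 4.3 fail when the size of the largest clique is bounded, that is, for flag complexes of bounded dimension. The argument is Zykov's symmetrization applied to several quantities at once, in the manner of F\"uredi and Maleki \cite{fm}. For integer weights we use the pigeonhole argument of Eisenbrand and Shmonin \cite{es}.

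For a graph $H$ with nonnegative vertex weights $w$, let $\cl_j(H,w)$ be the sum, over its $j$-cliques, of the product of their weights. If the weights are integers, this is the $j$-th clique number of the graph obtained by replacing each vertex $v$ by an independent set of $w_v$ copies. Let $\mathcal{H}_r$ be the set of graphs that have neither a clique nor an independent set of size $r+1$. By Ramsey's theorem, $\mathcal{H}_r$ is finite up to isomorphism.

\begin{theorem}
Fix $r\geq2$.
\begin{enumerate}
\item[(a)] The closure of the set of vectors $(t_2(G),\dots,t_r(G))$, over graphs $G$ with $\cl_{r+1}(G)=0$, is
$$\bigcup_{H\in\mathcal{H}_r}\Big\{\big(j!\,\cl_j(H,w)\big)_{j=2}^r\ :\ w\geq0,\ \sum_vw_v=1\Big\}.$$
In particular, it is semialgebraic, and it is decidable whether a polynomial inequality with rational coefficients holds on it.
\item[(b)] The set of vectors $(\cl_1(G),\dots,\cl_r(G))$, over graphs $G$ with $\cl_{r+1}(G)=0$, is in NP.
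\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ have $N$ vertices and no $(r+1)$-clique. Among the induced subgraphs $H$ of $G$ with positive real weights such that $\cl_j(H,w)=\cl_j(G)$ for $1\leq j\leq r$, choose one with the fewest vertices. Let $I$ be an independent set of $H$. A clique meets $I$ at most once, so
$$\big(\cl_j(H,w)\big)_{j=1}^r=z_0+\sum_{v\in I}w_vz_v,$$
where the vectors $z_0,z_v\in\mathbb{R}_{\geq0}^r$ do not depend on the weights in $I$. Each $z_v$ with $v\in I$ has first coordinate $1$.

If $|I|>r$, then the $z_v$ satisfy a linear relation, and its coefficients sum to zero. Changing the weights along this relation until one becomes zero contradicts minimality. So $H\in\mathcal{H}_r$. Dividing the weights by $N$ shows that the density vector of $G$ lies in the union in (a), which is compact. Conversely, every point of the union is a limit of density vectors, as we see by scaling up the weights and rounding them. The last assertion of (a) follows from Tarski's elimination of quantifiers \cite{tarski}.

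For (b), make the same minimal choice with positive integer weights. Every sum of the $z_v$ over a subset of $I$ lies in $\{0,\dots,N^r\}^r$. If $2^{|I|}>(N^r+1)^r$, then two different subsets have the same sum. We may take them to be disjoint, and they have the same size, so both are nonempty. Subtract the least weight in the first subset from each of its weights, and add it to each weight in the second. This again contradicts minimality.

Hence every independent set of $H$ has size at most $b=\lfloor r\log_2(N^r+1)\rfloor$. By the Erd\H{o}s-Szekeres bound for Ramsey numbers, $H$ has fewer than $\binom{r+b}{r}$ vertices, which is polynomial in $\log N$. So $(H,w)$ is a certificate of polynomial size. It can be checked by listing all sets of at most $r+1$ vertices of $H$.
\end{proof}

Two questions remain. We do not know the least $d$ for which Theorems~\ref{undecidable} and~\ref{lower} hold. We also do not know whether it is decidable if a given rational vector is a limit of clique density vectors of graphs.

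\begin{thebibliography}{99}
\bibitem{br} G. Blekherman and A. Raymond, The lower boundary of the $\{K_2,K_p,K_q\}$-profile, preprint, arXiv:2611.16140.
\bibitem{bollobas} B. Bollob\'as, On complete subgraphs of different orders, Math. Proc. Cambridge Philos. Soc. 79 (1976), 19--24.
\bibitem{cgw} F. Chung, R. Graham, and R. Wilson, Quasi-random graphs, Combinatorica 9 (1989), 345--362.
\bibitem{ckm} J. Cooper, D. Kr\'al', and T. Martins, Finitely forcible graph limits are universal, Adv. Math. 340 (2018), 819--854.
\bibitem{es} F. Eisenbrand and G. Shmonin, Carath\'eodory bounds for integer cones, Oper. Res. Lett. 34 (2006), 564--568.
\bibitem{boas} P. van Emde Boas, The convenience of tilings, in: Complexity, Logic, and Recursion Theory, Dekker, New York, 1997, pp. 331--363.
\bibitem{balanced} A. Frohmader, Face vectors of flag complexes, Israel J. Math. 164 (2008), 153--164.
\bibitem{source} A. Frohmader, A Kruskal-Katona type theorem for graphs, J. Combin. Theory Ser. A 117 (2010), 17--37.
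\bibitem{fm} Z. F\"uredi and Z. Maleki, The minimum number of triangular edges and a symmetrization method for multiple graphs, arXiv:1411.0771.
\bibitem{gghs} T. Gervens, M. Grohe, L. H\"artel, and P. da Silva Fonseca, The complexity of homomorphism reconstruction revisited, arXiv:2602.12780.
\bibitem{hn} H. Hatami and S. Norine, Undecidability of linear inequalities in graph homomorphism densities, J. Amer. Math. Soc. 24 (2011), 547--565.
\bibitem{chordal} J. Herzog, T. Hibi, S. Murai, N. Trung, and X. Zheng, Kruskal-Katona type theorems for clique complexes arising from chordal and strongly chordal graphs, Combinatorica 28 (2008), 315--323.
\bibitem{katona} G. Katona, A theorem of finite sets, in: Theory of Graphs, Academic Press, New York, 1968, pp. 187--207.
\bibitem{kruskal} J.B. Kruskal, The number of simplices in a complex, in: Mathematical Optimization Techniques, University of California Press, Berkeley, 1963, pp. 251--278.
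\bibitem{llz} H. Li, H. Liu, and Y. Zhang, A higher-order clique density theorem, preprint, arXiv:2607.06545.
\bibitem{sos} L. Lov\'asz and V.T. S\'os, Generalized quasirandom graphs, J. Combin. Theory Ser. B 98 (2008), 146--163.
\bibitem{ls} L. Lov\'asz and B. Szegedy, Limits of dense graph sequences, J. Combin. Theory Ser. B 96 (2006), 933--957.
\bibitem{mwz} J. Ma, T. Wang, and T. Zhu, On clique-to-clique densities, preprint, arXiv:2606.31967.
\bibitem{nevo} E. Nevo, Complexity yardsticks for $f$-vectors of polytopes and spheres, arXiv:1908.09628.
\bibitem{nikiforov} V. Nikiforov, The number of cliques in graphs of given order and size, Trans. Amer. Math. Soc. 363 (2011), 1599--1618.
\bibitem{razborov} A. Razborov, On the minimal density of triangles in graphs, Combin. Probab. Comput. 17 (2008), 603--618.
\bibitem{reiher} C. Reiher, The clique density theorem, Ann. of Math. 184 (2016), 683--707.
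\bibitem{sfm} J. Seiferas, M. Fischer, and A. Meyer, Separating nondeterministic time complexity classes, J. ACM 25 (1978), 146--167.
\bibitem{st} A. Shapira and M. Tyomkyn, Quasirandom graphs and the pantograph equation, arXiv:2101.08173.
\bibitem{tarski} A. Tarski, A Decision Method for Elementary Algebra and Geometry, University of California Press, Berkeley, 1951.
\bibitem{turan} P. Tur\'an, Eine Extremalaufgabe aus der Graphentheorie, Mat. Fiz. Lapok 48 (1941), 436--452.
\bibitem{zheng} H. Zheng, Face enumeration on flag complexes and flag spheres, arXiv:1809.06835.
\bibitem{zykov} A.A. Zykov, On some properties of linear complexes, Amer. Math. Soc. Transl. (1952), no. 79.
\end{thebibliography}

\end{document}
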